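\documentclass[a4paper,12pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bj}{\mathbf{j}}

\title{Minimum-degree thresholds for colour-biased Hamilton cycles in hypergraphs of every uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $k\ge3$, $1\le d<k$ and $r\ge2$, we find the asymptotically optimal minimum $d$-degree condition under which an $r$-coloured $k$-graph has a colour-biased tight Hamilton cycle. The case $d=1$, $r=2$ proves a conjecture of Behague, Clemen, Hyde and Morrison. We also determine the uncoloured threshold for all $k$ and $d$, proving a conjecture of Lang and Sanhueza-Matamala.
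\end{abstract}

\section{Introduction}

A \emph{colour-bias} problem asks when every $r$-colouring of the edges of a (hyper)graph admits a copy of a given structure in which some colour has a share noticeably larger than $1/r$. For Hamilton cycles in graphs, the optimal minimum degree condition was found in~\cite{BCJP,FHLT,GKM}. Perfect matchings in hypergraphs were treated in~\cite{BTZ,HLM}, among other papers. Here we consider \emph{tight Hamilton cycles} in a $k$-uniform hypergraph ($k$-graph) $H$: cyclic orderings of $V(H)$ in which any $k$ consecutive vertices form an edge. The \emph{minimum $d$-degree} $\delta_d(H)$ is the least number of edges containing a given set of $d$ vertices. All thresholds below are asymptotic and are given as fractions of $\binom{n}{k-d}$, where $n=|V(H)|$.

We first recall what is known without colours. For $\ell\ge1$, let
\begin{equation}\label{eq:beta}
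\beta_\ell:=\min_{0\le p\le1}\max_m\Prob(\Bin(\ell,p)=m)
=\binom{\ell}{\lfloor\ell/2\rfloor}\frac{\lceil\ell/2\rceil^{\lceil\ell/2\rceil}(\lfloor\ell/2\rfloor+1)^{\lfloor\ell/2\rfloor}}{(\ell+1)^\ell}.
\end{equation}
Han and Zhao~\cite{HZ} showed that the minimum $d$-degree threshold for tight Hamilton cycles is at least $1-\beta_{k-d}$, and Lang and Sanhueza-Matamala~\cite[Conjecture~11.2]{LS22} conjectured that equality holds. This was proved for $k-d=1$ in~\cite{RRS}, for $k-d=2$ in~\cite{LS22,PRRS,RRRSS} and for $k-d=3$ in~\cite{LSV}. Recently, Lin, Wang, Zhang and Zhou~\cite{LWZZ} proved it whenever $k-d$ is odd and $d\ge2(k-d)\beta_{k-d}$. For vertex degree, that is $d=1$, these results cover only $k\le4$.

With colours, Gishboliner, Glock and Sgueglia~\cite{GGS} showed that the threshold for $d=k-1$ stays at $1/2$; see Sun~\cite{Sun} for an extension to cycles with smaller overlaps. The following theorem shows that for vertex degree the colours can matter, as the uncoloured threshold is $5/9$.

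\begin{thm}[Behague, Clemen, Hyde and Morrison~\cite{BCHM}]\label{thm:BCHM}
Given $\alpha>0$ there is $\delta>0$ such that, for large $n$, every $2$-coloured $n$-vertex $3$-graph $H$ with $\delta_1(H)\ge(\frac34+\alpha)\binom n2$ has a tight Hamilton cycle in which some colour appears at least $(\frac12+\delta)n$ times.
\end{thm}

We extend Theorem~\ref{thm:BCHM} to every uniformity, every type of degree and every number of colours. Put
\[
\kappa_{k,r}:=(k-1)\,\frac{r-1}{kr}\left(1-\frac{r-1}{kr}\right)^{k-2}
\]
and
\[
b(k,d,r):=\begin{cases}
1/4&\text{if $d=1$ and $(k,r)=(3,2)$},\\
\min\{\beta_{k-1},\kappa_{k,r}\}&\text{if $d=1$ and $(k,r)\ne(3,2)$},\\
\beta_{k-d}&\text{if $d\ge2$}.
\end{cases}
\]

\begin{thm}\label{thm:main}
Let $k\ge3$, $1\le d<k$, $r\ge2$ and $\alpha>0$. There is $\delta>0$ such that, for large $n$, every $r$-coloured $n$-vertex $k$-graph $H$ with
\[
\delta_d(H)\ge\bigl(1-b(k,d,r)+\alpha\bigr)\binom{n}{k-d}
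\]
has a tight Hamilton cycle in which some colour appears at least $(\frac1r+\delta)n$ times.
\end{thm}

For $d=1$, $r=2$ and $k\ge4$ this is Conjecture~6.2 of~\cite{BCHM}. Its first case $k=4$, where the threshold is $365/512$, was conjectured by H\`an, Lang, Marciano, Pavez-Sign\'e, Sanhueza-Matamala, Treglown and Z\'arate-Guer\'en~\cite{HLM}. For $3$-graphs with $r\ge3$ colours, the vertex degree threshold is $(5r^2+2r+2)/(9r^2)$. Unlike for two colours, this exceeds the threshold for colour-biased perfect matchings from~\cite{HLM}. Our proof also settles the uncoloured conjecture.

\begin{thm}\label{thm:plain}
Let $k\ge3$, $1\le d<k$ and $\alpha>0$. For large $n$, every $n$-vertex $k$-graph $H$ with $\delta_d(H)\ge(1-\beta_{k-d}+\alpha)\binom{n}{k-d}$ has a tight Hamilton cycle.
\end{thm}

Neither degree condition can be lowered asymptotically. Observe that as $e$ runs around a tight Hamilton cycle, the quantity $|e\cap W|$, for a fixed vertex set $W$, changes by at most one at each step and has average $k|W|/n$.
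\begin{itemize}
\item Following~\cite{HZ}, let $|W|=\lfloor pn\rfloor$, where $p$ attains the minimum defining $\beta_{k-d}$, and take all $k$-sets $e$ with $|e\cap W|\ne\lfloor k|W|/n\rfloor$. The relative minimum $d$-degree is at least $1-\beta_{k-d}-o(1)$, and there is no tight Hamilton cycle.
\item Let $W$ be the union of disjoint sets $V_2,\dots,V_r$ of size $n/(kr)$, and take all $k$-sets $e$ with $|e\cap W|\ne2$. The relative minimum vertex degree is $1-\kappa_{k,r}-o(1)$. Give $e$ colour $i$ if $e\cap W$ is a single vertex of $V_i$, and colour $1$ otherwise. All edges of a tight Hamilton cycle have $|e\cap W|\le1$, so every colour appears exactly $n/r$ times. For $r=2$ this example is from~\cite{BCHM,HLM}.
\item For $(k,d,r)=(3,1,2)$, use the example in~\cite{BCHM}: let $|W|=n/2$, take the triples with $|e\cap W|\in\{1,2\}$, and give $e$ colour $|e\cap W|$.
\end{itemize}

Our proof is isoperimetric. A tight component of a link can only be adjacent to non-edges, so it has small vertex boundary. Lin, Wang, Zhang and Zhou~\cite{LWZZ} combined this observation with a theorem of Harper to find link components of density above $1/2$ when $k-d$ is odd. Two obstacles remained. For even $k-d$ the density can be below $1/2$, so it does not force components of different links to meet. For small $d$, their matching estimate is too weak. We overcome both by working with the boundary itself, in Lemmas~\ref{lem:intersect} and~\ref{lem:light}.

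Section~\ref{sec:defs} fixes notation and states three lemmas, which are proved in Sections~\ref{sec:large}, \ref{sec:key} and~\ref{sec:embed}. We deduce both theorems in Section~\ref{sec:main} and close with some questions in Section~\ref{sec:concl}.

\section{Definitions and proof outline}\label{sec:defs}

\subsection{Notation and basic definitions}

A \emph{tight walk} is a sequence of vertices in which any $k$ consecutive terms form an edge; it is a \emph{tight path} if no vertex is repeated. An \emph{ordered edge} is a $k$-tuple whose entries form an edge. A \emph{perfect fractional matching} is a weighting $\omega\ge0$ of the edges with $\sum_{e\ni v}\omega(e)=1$ for each vertex $v$. The \emph{share} of a colour in $\omega$ is the proportion of the total weight carried by that colour. We write $\e_i$ for the $i$th unit vector and $\bar w$ for the average of a function $w$ on a finite set. Constants in a hierarchy $a\ll a'\ll\cdots$ are chosen from right to left and may also depend on $k$ and $r$.

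\begin{setup}\label{setup}
From now on, fix $k\ge3$, $1\le d<k$ and $r\ge1$. Write $\ell:=k-d$, $\beta:=\beta_\ell$ and $b:=b(k,d,r)$, where $b(k,d,1):=\beta$. Thus $b\le\beta$.
\end{setup}

A \emph{product space} is a finite set $\Omega=\Omega_1\times\dots\times\Omega_\ell$ with a product probability measure $\mu=\mu_1\times\dots\times\mu_\ell$. Points of weight zero are allowed, and $\mu$ is uniform unless we say otherwise. Two tuples are \emph{adjacent} if they differ in exactly one coordinate, and \emph{components} of a set of tuples refer to this adjacency. The \emph{boundary} $\partial A$ of $A\subseteq\Omega$ consists of the points outside $A$ with a neighbour in $A$, and $N(A):=A\cup\partial A$.

\begin{define}[Large sets]
A subset $A$ of a product space is \emph{large} if $\mu(\partial A)<\beta$ and $\mu(A)>(1-\beta)/2$.
\end{define}

\begin{define}[$\eta$-dense]
Let $R$ be a $k$-graph on $V$ with $|V|>k$. For a $d$-tuple $S$ of distinct vertices, the \emph{link} $R_S$ is the set of $x\in V^\ell$ such that $(S,x)$ is an ordered edge. For $\eta>0$, we call $R$ \emph{$\eta$-dense} if $\mu(R_S)\ge1-b+\eta$ for every $S$.
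\end{define}

\subsection{Proof outline}

We study subgraphs of $H$ on a large but bounded number of vertices. The first lemma says that each dense $k$-graph has a distinguished tight component. Its properties are modelled on the Hamilton frameworks of Lang and Sanhueza-Matamala~\cite{LS22,LS24}.

\begin{lem}\label{lem:dominant}
Let $R$ be an $\eta$-dense $k$-graph on $V$. One component of the set of ordered edges of $R$ contains more than half of them. It is the set of ordered edges of a subgraph $K=K(R)$ with the following properties.
\begin{enumerate}[(i)]
\item Every link $K_S$ is large, with $\mu(\partial K_S)\le b-\eta$.
\item Any two links of $K$ intersect. In particular, for distinct $u,v\in V$ there is a $(k-1)$-set that forms an edge of $K$ with each of $u$ and $v$.
\item Any two ordered edges of $K$ are the two ends of a tight walk in $K$, whose number of terms can be prescribed modulo $k$.
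\item $K$ has a perfect fractional matching in which every edge has positive weight.
\item If $Y\subseteq V$ satisfies $|Y|>k$ and $|Y|\ge(1-\frac{\eta}{2\ell})|V|$, then $R[Y]$ is $\frac\eta2$-dense and $K(R[Y])\subseteq K$.
\end{enumerate}
\end{lem}

Now let $R$ carry a colouring $c\colon E(R)\to[r]$, and let $\varphi_i(R)$ be the largest share of colour $i$ in a perfect fractional matching of $K(R)$. The next notion plays the role that the absence of switchers has in~\cite{BCHM,HLM}.

\begin{define}[Rigid]
An $\eta$-dense coloured $k$-graph $R$ is \emph{rigid} if there is a \emph{potential} $w\colon V(R)\to\mathbb R^r$ with $\sum_{v\in e}w(v)=\e_{c(e)}$ for every edge $e$ of $K(R)$.
\end{define}

\begin{fact}\label{fact:rigid}
If $R$ is rigid, then its potential $w$ is unique, every difference $w(u)-w(v)$ has the form $\e_i-\e_j$ (possibly with $i=j$), and $\varphi_i(R)=k\bar w_i$. If $R$ is not rigid, then $\sum_i\varphi_i(R)>1$.
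\end{fact}

\begin{proof}
Lemma~\ref{lem:dominant}(ii) gives the form of the differences. It also shows that the difference of two potentials is constant, and hence zero. Double counting shows that colour $i$ has share $k\bar w_i$ in every perfect fractional matching. If there is no potential, then by linear algebra some real weighting of the edges of $K(R)$ has sum zero at every vertex and non-zero sum on some colour. Adding a small multiple of it to the matching from Lemma~\ref{lem:dominant}(iv) changes the shares.
\end{proof}

The value of $b$ enters only through the next lemma.

\begin{lem}[Key Lemma]\label{lem:key}
Let $r\ge2$ and $1/s,\gamma\ll\eta$. If $R$ is a rigid $\eta$-dense coloured $k$-graph on $s$ vertices, then $\varphi_i(R)\ge1/r+2\gamma$ for some colour $i$.
\end{lem}

Finally, fractional matchings in small subgraphs can be turned into a Hamilton cycle.

\begin{lem}\label{lem:embed}
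Let $1/n\ll\delta\ll1/t\ll\eta$, and let $H$ be an $r$-coloured $k$-graph on $n$ vertices. Let $\mathcal T$ be a $t$-graph on $V(H)$ with $\delta_1(\mathcal T)\ge(1-\frac1{4t})\binom{n-1}{t-1}$ such that $H[T]$ is $\eta$-dense for all $T\in\mathcal T$. Then there is a non-empty list $T_1,\dots,T_L\in\mathcal T$ such that, for each colour $i$, some tight Hamilton cycle of $H$ has at least
\[
\Bigl(\frac1L\sum_{j=1}^L\varphi_i(H[T_j])-\delta\Bigr)n
\]
edges of colour $i$.
\end{lem}

\section{Large sets: proof of Lemma~\ref{lem:dominant}}\label{sec:large}

\subsection{Preliminaries on product spaces}

An integer $m\in\{0,\dots,\ell\}$ is a mode of $\Bin(\ell,p)$ exactly when $m\le(\ell+1)p\le m+1$. On this interval of $p$, the probability of $m$ is smallest at an endpoint $p=j/(\ell+1)$, where it equals $h_j:=\Prob(\Bin(\ell+1,p)=j)$. As $j^j/j!$ is log-convex, $h_j$ is smallest for $j=\lceil\ell/2\rceil$. This proves the equality in~\eqref{eq:beta}. Adding an independent variable cannot increase the largest point probability, so $\beta_\ell$ is non-increasing in $\ell$.

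We use three classical facts. They are Stirling's bounds~\cite[Chapter~10, Lemma~7]{MS}, the median--mean inequality for the beta distribution~\cite{GM}, and Simmons' inequality (see~\cite{PR}).

\begin{fact}\label{fact:bin}
Let $1\le j\le\ell$ and $p=j/(\ell+1)$.
\begin{enumerate}[(i)]
\item $\bigl(8(\ell+1)p(1-p)\bigr)^{-1/2}\le h_j\le\bigl(2\pi(\ell+1)p(1-p)\bigr)^{-1/2}$.
\item If $p\le1/2$, then $\Prob(\Bin(\ell,p)\ge j)\ge1/2$.
\item If $p\ge1/2$, then $\Prob(\Bin(\ell+1,p)<j)\le\Prob(\Bin(\ell+1,p)>j)$.
\end{enumerate}
\end{fact}

\begin{thm}[Harper~\cite{Harper}; see also {\cite[Section~2]{LWZZ}}]\label{thm:harper}
For every non-empty proper subset $A$ of $[s]^\ell$ there are $p\in(0,1)$ and $0\le m<\ell$ such that $Z\sim\Bin(\ell,p)$ satisfies $\mu(A)=\Prob(Z>m)$ and $\mu(\partial A)\ge\Prob(Z=m)$.
\end{thm}

Set $g:=\sqrt{3/(8(\ell+1))}$. Then $g<1/2$, and $g>\beta/2$ by Fact~\ref{fact:bin}(i).

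\begin{lem}\label{lem:gap}
In any product space, if $\mu(\partial A)<\beta$, then $\mu(A)\le\frac12-g$ or $\mu(N(A))\ge\frac12+g$.
\end{lem}

\begin{proof}
By continuity we may take all weights to be positive and rational. Splitting points into copies, we may then assume that $\Omega=[s]^\ell$ with the uniform measure. The claim is trivial if $A\in\{\emptyset,\Omega\}$, so take $p,m,Z$ from Theorem~\ref{thm:harper}. Since $\Prob(Z=m)<\beta$, the integer $m$ is not a mode of $Z$.

Suppose that $p>j/(\ell+1)$, where $j:=m+1$. We show that $\Prob(Z<m)\le\frac12-g$, which gives the second outcome. By monotonicity it suffices to do so for $p=j/(\ell+1)$, when $\Prob(Z=m)=h_j$. If $p\le1/2$, then Fact~\ref{fact:bin} gives $\Prob(Z<m)\le\frac12-h_j\le\frac12-g$. If $p>1/2$, it gives
\[
\Prob(Z<m)=\Prob(\Bin(\ell+1,p)<j)-(1-p)h_j\le\tfrac12-\left(\tfrac32-p\right)h_j\le\tfrac12-g,
\]
because $(\frac32-p)^2\ge3p(1-p)$. If instead $p<m/(\ell+1)$, the same argument applied to $\ell-Z$ gives $\Prob(Z>m)\le\frac12-g$.
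\end{proof}

\begin{cor}\label{cor:deform}
No set has both $\mu(\partial A)<\beta$ and $\mu(A)=(1-\beta)/2$. Hence, if $\mu$ varies continuously while $\mu(\partial A)<\beta$, then $A$ is large either throughout or never. Every large set has $\mu(N(A))\ge\frac12+g>(1+\beta)/2$.
\end{cor}

We will repeatedly use two operations. Note first that deleting points of weight zero from some $\Omega_i$ preserves $\mu(A)$ and does not increase $\mu(\partial A)$, while splitting a point into copies changes neither.

\medskip\noindent\textbf{Compression.} Order each $\Omega_i$ and view it as $[0,1]$ cut into intervals. On every line in direction $i$, replace the section of $A$ by the final segment of the same measure, subdividing intervals as necessary. This does not increase $\mu(N(A))$. Indeed, a line that meets $A$ lies in $N(A)$. On any other line, $N(A)$ is the union of the sections of $A$ on the adjacent parallel lines, and compression makes these sections nested. Compressing in each direction in turn produces an up-set of the same measure, which lies in every up-set containing $A$. If we compress $A$ upwards and a disjoint set downwards, they remain disjoint.

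\medskip\noindent\textbf{Two-point reduction.} If all factors but $\mu_i$ are fixed, the measure of any set is linear in $\mu_i$. Given two linear functions $f,f'$ of $\mu_i$, the minimum of $f'$ over the probability measures with the current value of $f$ is attained by a measure supported on at most two points. Move $\mu_i$ to this measure along a segment, delete the points of weight zero, and if only one point is left, split it in two. After doing this for each $i$, we have $\Omega=\{0,1\}^\ell$ with all $p_i:=\mu_i(1)$ in $(0,1)$. If $\mu(\partial A)$ is one of $f,f'$ at every step, then it does not increase, and a large set $A$ stays large by Corollary~\ref{cor:deform}.

\subsection{Large sets intersect}

We need two further lemmas. The first uses an argument of Hoeffding~\cite{Hoeffding}. Recall that a sum of independent Bernoulli variables has a log-concave distribution.

\begin{lem}\label{lem:mode}
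Let $Z$ be a sum of $\ell$ independent Bernoulli variables with $\Prob(Z=j-1)=\Prob(Z=j)>0$. Then $\Prob(Z=j)\ge\beta$.
\end{lem}

\begin{proof}
By log-concavity the common value is the largest point probability, so it is at least $1/(\ell+1)$. The parameter vectors satisfying the hypothesis therefore form a compact set. Choose one that minimises the common value and, subject to that, has the fewest entries in $(0,1)$.

Suppose that two such entries $p_1,p_2$ differ. The law of $Z$ is an affine function of $(y,z)=(p_1+p_2,p_1p_2)$, so there is a line through $(y,z)$ on which the two probabilities stay equal. By minimality they are constant on this line. The discriminant $y^2-4z$ is convex on the line, so it stays positive in one direction. Moving in that direction until $p_1$ or $p_2$ reaches $0$ or $1$ contradicts our choice. Hence $Z$ is a translate of a binomial variable with at most $\ell$ trials, and~\eqref{eq:beta} applies.
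\end{proof}

The second is a variant, for unequal weights, of an inequality of Bollob\'as and Leader~\cite{BL}. Give $\{0,1\}^\ell$ a product measure with all $p_i\in(0,1)$. Let $\xi$ be a random point, let $U$ be independent and uniform on $[0,1]$, and put
\[
G(u):=\Prob(U+\xi_2+\dots+\xi_\ell\ge u).
\]
This function is continuous, and decreases strictly from $1$ to $0$ on $[0,\ell]$.

\begin{lem}\label{lem:cube}
If $A\subseteq\{0,1\}^\ell$ is a non-empty up-set with $\mu(A)=G(u)$, then $\mu(N(A))\ge G(u-1)$.
\end{lem}

\begin{proof}
We use induction on $\ell$. For $\ell=1$, the set $N(A)$ is the whole space. Let $\ell\ge2$, let $p:=p_\ell$, and let $G_0$ be the corresponding function for the first $\ell-1$ coordinates, so that $G(u)=pG_0(u-1)+(1-p)G_0(u)$. Define $\psi$ on $[0,1]$ by $\psi(G_0(v))=G_0(v-1)$ for $0\le v\le\ell-1$. Then $\psi(G_0(v))\ge G_0(v-1)$ for all real $v$. The function $\psi$ is non-decreasing and piecewise linear. Its slopes are the ratios of consecutive point probabilities of $\xi_2+\dots+\xi_{\ell-1}$, so it is concave by log-concavity.

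Let $A_0\subseteq A_1$ be the sections of $A$ at $x_\ell=0$ and $x_\ell=1$, with measures $a_0\le a_1$. The sections of $N(A)$ are $N(A_0)\cup A_1$ and $N(A_1)$. If $a_1\ge G_0(u-1)$, then
\[
\mu(N(A))\ge p\psi(a_1)+(1-p)a_1\ge G(u-1).
\]
Otherwise $G_0(u)<a_0\le a_1<G_0(u-1)$. Both sections are then non-empty, and concavity gives
\[
\mu(N(A))\ge p\psi(a_1)+(1-p)\psi(a_0)\ge p\psi(G_0(u-1))+(1-p)\psi(G_0(u))\ge G(u-1).\qedhere
\]
\end{proof}

The next lemma generalises the fact, used by Cooley and Mycroft~\cite{CM}, that the largest components of two graphs of density above $5/9$ on the same vertex set share an edge.

\begin{lem}\label{lem:intersect}
Any two large subsets of a product space intersect.
\end{lem}

\begin{proof}
Suppose that $A$ and $B$ are large and disjoint. Compress $A$ upwards and $B$ downwards, and apply the two-point reduction with $f=\mu(\partial A)$ and $f'=\mu(\partial B)$. Write $\mu(A)=G(u)$ and $\mu(B)=1-G(v)$ with $u,v\in[0,\ell]$, and note that $u\ge v$ by disjointness. Put $D(y):=G(y-1)-G(y)$. Lemma~\ref{lem:cube} and its mirror image give
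\[
D(u)\le\mu(\partial A)<\beta\qquad\text{and}\qquad D(v+1)\le\mu(\partial B)<\beta.
\]

Let $Z_\theta$ be a sum of independent Bernoulli variables with parameters $\theta,p_2,\dots,p_\ell$. For $j\in\mathbb Z$ and $\theta\in[0,1]$ we have
\[
G(j-\theta)=\Prob(Z_\theta\ge j)\qquad\text{and}\qquad D(j-\theta)=\Prob(Z_\theta=j-1).
\]
Apply Corollary~\ref{cor:deform}, with these parameters, to the set $\{x\in\{0,1\}^\ell:\sum x_i\ge j\}$ and to its complement. It follows that, for all real $y$,
\begin{equation}\label{eq:barrier}
G(y)=\tfrac{1-\beta}2\ \Longrightarrow\ D(y)\ge\beta,\qquad
1-G(y)=\tfrac{1-\beta}2\ \Longrightarrow\ D(y+1)\ge\beta.
\end{equation}

Choose $j$ so that $j-1$ is a mode of $Z_0$. Since $D$ interpolates a log-concave sequence linearly, it is non-decreasing up to $j$ and non-increasing afterwards. By the intermediate value theorem there is $y_0\in[j-1,j]$ with $D(y_0)=D(y_0+1)$. This value is positive, so it is at least $\beta$ by Lemma~\ref{lem:mode}. Thus $D\ge\beta$ on $[y_0,y_0+1]$.

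If $u\ge y_0$, then $u>y_0+1$, so $D<\beta$ on $[u,\infty)$. But $G$ takes the value $(1-\beta)/2$ on this interval, contradicting~\eqref{eq:barrier}. Similarly, if $v\le y_0$, then $D(y+1)<\beta$ for all $y\le v$, which contradicts the second part of~\eqref{eq:barrier}. Hence $u<y_0<v$, contrary to $u\ge v$.
\end{proof}

\begin{cor}\label{cor:ratio}
Every large set satisfies $\mu(A)\ge\beta>\mu(\partial A)$.
\end{cor}

\begin{proof}
If $\mu(A)<\beta$, then the complement of $A$ is large as well.
\end{proof}

\subsection{Large sets contain light points}

The following lemma supplies the fractional matchings. We show that, in an extremal case, the boundary of a large set can be matched into the set, and we average over this matching.

\begin{lem}\label{lem:light}
Let $A\subseteq V^\ell$ be large, and let $w\colon V\to\mathbb R$ be non-constant. Then some $x\in A$ satisfies $\sum_{i=1}^\ell w(x_i)<(\ell+1)\bar w-\min w$.
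\end{lem}

\begin{proof}
We may assume that $\min w=0$. In each coordinate, move a little mass to a zero of $w$, so that the mean of $w$ drops and $A$ stays large. Rescale $w$ to make the new mean $1$. It now suffices to find $x\in A$ with $\sum w(x_i)\le\ell+1$. Suppose instead that all these sums are at least some $\Lambda>\ell+1$.

A \emph{configuration} consists of a product space, functions $w_i\colon\Omega_i\to[0,\max w]$ of mean $1$, and a large set $A$ on which $\sum w_i(x_i)\ge\Lambda$. Call it \emph{simple} if $\Omega=\{0,1\}^\ell$, each $w_i$ is non-decreasing and $A$ is an up-set. Given any configuration, we can order $\Omega_i$ by $w_i$, compress, and apply the two-point reduction with the mean of $w_i$ fixed. This produces a simple configuration with all $p_i\in(0,1)$ and no larger boundary. By Corollary~\ref{cor:deform}, the simple configurations with $\mu(\partial A)$ at most a given number below $\beta$ form a compact set. Hence some configuration minimises $m:=\mu(\partial A)$, and we may take it to be simple with all $p_i\in(0,1)$. Since $A$ is non-empty and misses the all-zero point, $m>0$.

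We claim that
\begin{equation}\label{eq:hall}
\mu(N(X)\cap A)\ge\mu(X)\qquad\text{for every }X\subseteq\partial A.
\end{equation}
If $X$ violates this, partition $\Omega$ into
\[
A':=A\setminus N(X),\qquad B:=(\Omega\setminus N(A))\cup X,\qquad W:=(\partial A\setminus X)\cup(N(X)\cap A).
\]
Then $\mu(W)<m<\beta$, and $W$ contains both $\partial A'$ and $\partial B$. As $B$ is disjoint from $A$, Lemma~\ref{lem:intersect} gives $\mu(B)\le(1-\beta)/2$. Therefore $\mu(A')>(1-\beta)/2$. So $A'$ is a large subset of $A$ with smaller boundary, which is a contradiction.

By~\eqref{eq:hall} and the weighted form of Hall's theorem, there is a flow in which each $x\in\partial A$ sends a total of $\mu(x)$ to its neighbours in $A$, and each $y\in A$ receives at most $\mu(y)$. Since $A$ is an up-set, the flow uses only steps from $x$ to $x+\e_i$. Let $\lambda_i$ be the total flow in direction $i$, so that $\sum\lambda_i=m$.

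Fix $i$ and put $\rho:=p_i/(1-p_i)$. Let $m_0$ and $m_1$ be the measures of the parts of $\partial A$ with $x_i=0$ and $x_i=1$, and let
\[
P:=\{x\in\partial A:x_i=0,\ x+\e_i\in A\}.
\]
Consider the points $x\in\partial A$ with $x_i=1$. For each of them, $x-\e_i\notin A\cup P$. Those with $x-\e_i\in\partial A$ therefore have total measure at most $\rho(m_0-\mu(P))$. For the others, every neighbour $y\in A$ satisfies $y-\e_i\notin A$, so all their flow ends in $P+\e_i$. The flow in direction $i$, which starts at points with $x_i=0$, also ends in $P+\e_i$. This set has measure $\rho\mu(P)$. Adding up, we get $m_1+\lambda_i\le\rho m_0$, which rearranges to
\[
m_1+\lambda_i\le p_i(m+\lambda_i).
\]

Choose $y\in A$ at random, with probability proportional to the flow it receives. Then $\Prob(y_i=1)=(m_1+\lambda_i)/m\le p_i+p_i\lambda_i/m$. Since $p_i(w_i(1)-w_i(0))=1-w_i(0)\le1$, the expectation of $w_i(y_i)$ is at most $1+\lambda_i/m$. Summing over $i$ gives $\Lambda\le\ell+1$, a contradiction.
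\end{proof}

\subsection{From links to a tight component}

\begin{proof}[Proof of Lemma~\ref{lem:dominant}]
Fix $S$. One coordinate at a time, move $\mu_i$ along a segment to a point mass without increasing $\mu(V^\ell\setminus R_S)$. We end at a point of $R_S$; let $C_S$ be its component in $R_S$. As $\partial C_S$ is disjoint from $R_S$, its measure is below $\beta$ throughout. At the end $C_S$ has measure $1$. By Corollary~\ref{cor:deform}, it is therefore large for the uniform measure, and
\begin{equation}\label{eq:majority}
\mu(R_S\setminus C_S)\le1-\mu(N(C_S))<\tfrac{1-\beta}2<\mu(C_S).
\end{equation}
By Lemma~\ref{lem:intersect}, any two of the sets $C_S$ intersect. The $d$-tuples of distinct vertices form a connected set, so all ordered edges $(S,x)$ with $x\in C_S$ lie in one component. By~\eqref{eq:majority} this component contains more than half of the ordered edges. It is therefore invariant under permuting coordinates, and so it defines a subgraph $K$.

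The link $K_S$ is a union of components of $R_S$ that includes $C_S$. This gives (i) and (ii). The concatenation of two adjacent ordered edges is a tight walk, and an ordered edge can be extended one vertex at a time through its cyclic shifts. This gives (iii).

Suppose that (iv) fails. By Stiemke's form of Farkas' lemma, there is a non-zero $w\colon V\to\mathbb R$ with $\bar w\le0$ and with non-negative sum on every edge of $K$. Such a $w$ is non-constant. Let $S$ consist of $d$ vertices of smallest weight, let $m$ be the largest weight in $S$, and put $w':=\max\{w,m\}$ and $\Delta:=\sum_v(w'(v)-w(v))$. Then $S$ has weight $dm-\Delta$, and $\overline{w'}=\bar w+\Delta/|V|$. If $w'$ is non-constant, Lemma~\ref{lem:light} applied to $K_S$ and $w'$ yields an edge whose $w$-weight is less than
\[
(\ell+1)\overline{w'}+(d-1)m-\Delta\le k\overline{w'}-\Delta\le k\bar w\le0.
\]
If $w'$ is constant, then $\Delta>0$, and every edge of $K$ containing $S$ has weight $k\overline{w'}-\Delta<k\bar w\le0$. Both cases are contradictions.

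For (v), the set $Y^\ell$ has measure at least $1-\eta/2$ in $V^\ell$, so $R[Y]$ is $\frac\eta2$-dense. Take $S$ inside $Y$. By (i) and Corollary~\ref{cor:deform}, the link $K(R[Y])_S$ has measure greater than $(1-\beta+\eta)/2$ in $Y^\ell$, and hence greater than $(1-\beta)/2$ in $V^\ell$. By~\eqref{eq:majority} it meets $C_S$. So $K(R[Y])$ shares an edge with $K$, and by connectedness it lies in $K$.
\end{proof}

\section{Proof of the Key Lemma}\label{sec:key}

Let $R$ be as in Lemma~\ref{lem:key}, with vertex set $V$ and potential $w$. Write $K=K(R)$ and $\varphi_i=\varphi_i(R)$. Suppose for a contradiction that $\varphi_i<1/r+2\gamma$ for all $i$. The $\varphi_i$ sum to $1$, so $|\varphi_i-1/r|<2r\gamma$. In particular, every colour occurs in $K$.

\subsection{The structure of the colouring}

We first show that $K$ belongs to the family of coloured $k$-graphs identified for perfect matchings in~\cite{HLM}. No coordinate $w_i$ is constant, since colour $i$ occurs on some but not all edges. By Fact~\ref{fact:rigid}, each $w_i$ takes exactly two values, which differ by $1$. Let $I(v)$ be the set of those $i$ for which $w_i(v)$ is the larger value. Any two distinct sets $I(v)$ differ by exchanging one element. Consequently they all have the same size $q$, and they either contain a common $(q-1)$-set or lie in a common $(q+1)$-set. Their intersection is empty and their union is $[r]$. So they are precisely the singletons, or precisely the complements of singletons.

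Thus there are a partition $V=V_1\cup\dots\cup V_r$, a vector $w_0$ and a sign $\sigma\in\{1,-1\}$ with $w=w_0+\sigma\e_i$ on $V_i$. For $r=2$ we may take $\sigma=1$. The \emph{type} of a set or tuple is the vector counting its entries in $V_1,\dots,V_r$. With $\bj=(j_1,\dots,j_r):=-\sigma kw_0$, we find that
\begin{equation}\label{eq:type}
\text{every edge of $K$ of colour $i$ has type $\bj+\sigma\e_i$},\qquad\text{and}\qquad\frac{|V_i|}{s}=\frac{j_i+\sigma\varphi_i}{k}.
\end{equation}
The $j_i$ are non-negative integers, and they are positive if $\sigma=-1$. In particular $|V_i|\ge2$ for all $i$.

Suppose that $d\ge2$. Take $d$-tuples $S,S'$ which agree except that two vertices of $V_1$ are replaced by two vertices of $V_2$. A common point of $K_S$ and $K_{S'}$ gives two edges whose numbers of vertices in $V_1$ differ by $2$. This contradicts~\eqref{eq:type}.

So $d=1$ and $\ell=k-1$. Let $\nu$ be the probability measure on $V$ that is uniform on each $V_i$ and gives it mass $\nu_i:=(j_i+\sigma/r)/k$. It is within $r^2\gamma$ of the uniform measure in total variation. Since $\gamma\ll\eta$, Lemma~\ref{lem:dominant}(i) and Corollary~\ref{cor:deform} show that, for $\mu=\nu^\ell$,
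\begin{equation}\label{eq:links}
\text{every link $K_v$ is large and satisfies $\mu(\partial K_v)<b$.}
\end{equation}

Suppose that some set $W$ with $\nu(W)=(r-1)/(kr)$ meets each edge of $K$ at most once. Take $v\in W$ and apply the two-point reduction to $K_v$, keeping each $\mu_i(W)$ fixed. The resulting large set is the single point with no coordinate in $W$. Its boundary has measure $\kappa_{k,r}\ge b$, contrary to~\eqref{eq:links}. Such a set $W$ exists if $\sigma=-1$ and some $j_i=1$, namely $W=V_i$. It also exists if $\sigma=1$ and only one $j_i$ is non-zero, namely $W=V\setminus V_i$. Hence
\begin{equation}\label{eq:remaining}
\text{either $\sigma=1$ and at least two $j_i$ are positive, or $\sigma=-1$ and all $j_i\ge2$.}
\end{equation}

\subsection{Three or more colours}

Let $r\ge3$. We find a link $A=K_v$ with $\mu(\partial A)\ge\mu(A)$, contradicting Corollary~\ref{cor:ratio}.

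The \emph{move} $h\to i$ takes a type $\tau$ with $\tau_h\ge1$ to $\tau'=\tau-\e_h+\e_i$. Its \emph{ratio}
\[
\frac{\tau_h}{\nu_h}\cdot\frac{\nu_i}{\tau_i+1}
\]
is the measure of type $\tau'$ divided by that of type $\tau$. Take a random point of type $\tau$, choose one of its coordinates in $V_h$ at random, and resample it from $V_i$. The result is a random point of type $\tau'$. So if $A$ has no point of type $\tau'$, the part of $\partial A$ of type $\tau'$ has measure at least the ratio times the measure of the part of $A$ of type $\tau$.

It therefore suffices to list, for each type occurring in $A$, moves of total ratio at least $1$, such that all target types are distinct and do not occur in $A$. A target may be used twice if it is counted with half its ratio each time. By~\eqref{eq:remaining}, after relabelling the colours there are three cases. In the last two, for each $i\ge2$ we fix some $h=h(i)\notin\{1,i\}$.

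\medskip\noindent\textbf{Case A: $\sigma=1$, $j_1,j_2\ge1$ and $j_3=0$.} Take $v\in V_3$. Every edge of $K$ at $v$ has colour $3$, so all points of $A$ have type $\bj$. The moves $1\to2$ and $2\to1$ each have ratio at least $\frac r{r+1}\cdot\frac{r+1}{2r}=\frac12$.

\medskip\noindent\textbf{Case B: $\sigma=1$ and all $j_i\ge1$.} Take $v\in V_1$, so the possible types are $\bj-\e_1+\e_i$. For $i=1$, the moves $2\to1$ and $3\to1$ each have ratio at least $1/2$. For $i\ge2$, the moves $h\to1$ and $h\to i$ have ratios at least $3/4$ and $1/3$. Their targets are $\bj+\e_i-\e_h$ and $\bj-\e_1+2\e_i-\e_h$, so all targets are distinct.

\medskip\noindent\textbf{Case C: $\sigma=-1$ and all $j_i\ge2$.} Take $v\in V_1$, so the possible types are $\bj-\e_1-\e_i$. For $i=1$, the moves $2\to3$ and $3\to2$ each have ratio at least $5/9$. For $i\ge2$, the moves $i\to1$, $i\to h$ and $h\to1$ have ratios at least $5/12$, $5/18$ and $5/6$. Only the last target, $\bj-\e_i-\e_h$, can be repeated, and it is used at most twice. Finally, $\frac5{12}+\frac5{18}+\frac5{12}>1$.

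\subsection{Two colours}

Let $r=2$. By~\eqref{eq:remaining} we may assume that $\bj=(a,a')$ with $1\le a\le a'$ and $a+a'=\ell$. These are the colour patterns of the interior layer barriers of Deng, Tang and Yang~\cite{DTY}.

Take $v\in V_2$ and apply the two-point reduction to $K_v$, keeping each $\mu_i(V_1)$ fixed and writing $1$ for the point in $V_1$. We obtain a large set $A\subseteq\{0,1\}^\ell$ with $\mu(\partial A)<b$, where all $p_i$ equal $p:=(2a+1)/(2k)$. \emph{Layer $i$} consists of the points with $i$ ones; it has measure $\pi_i:=\Prob(\Bin(\ell,p)=i)$. The set $A$ lies in layers $a$ and $a+1$. If $k=3$, then $p=1/2$ and $\partial A\ne\emptyset$, so $\mu(\partial A)\ge1/4=b$, a contradiction. Hence $k\ge4$ and $a'\ge2$.

The normalised adjacency operator between layers $i$ and $i+1$ has second singular value $\lambda$ given by
\[
\lambda^2=\frac{i(\ell-i-1)}{(i+1)(\ell-i)}\le\Bigl(1-\frac2k\Bigr)^2,
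\]
by the standard formula for the eigenvalues of Johnson graphs. Tanner's bound~\cite{Tanner}, which follows from the Cauchy--Schwarz inequality, then shows that a set of density $u$ in one layer has a neighbourhood of density at least
\[
F(u):=\frac{u}{u+(1-2/k)^2(1-u)}\ge u
\]
in each adjacent layer. Let $\theta,\theta'$ be the densities of $A$ in layers $a$ and $a+1$, let $u:=\max\{\theta,\theta'\}$, and put
\[
M:=\pi_a+\pi_{a+1},\qquad B:=\pi_{a-1}+\pi_{a+2},\qquad C:=\min\{\pi_{a-1}+\pi_{a+1},\,\pi_a+\pi_{a+2}\}.
\]
We have
\[
\mu(\partial A)\ge\begin{cases}
\pi_{a-1}F(u)+\pi_{a+1}(F(u)-\theta')+\pi_{a+2}\theta'&\text{if }u=\theta,\\
\pi_{a-1}\theta+\pi_a(F(u)-\theta)+\pi_{a+2}F(u)&\text{if }u=\theta'.
\end{cases}
\]
As $a$ is the mode of $\Bin(\ell,p)$, these bounds can only decrease when $\theta'$ and $\theta$ are replaced by $u$. Therefore
\begin{equation}\label{eq:tanner}
\mu(\partial A)\ge Bu+C(F(u)-u).
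\end{equation}
Also, Corollary~\ref{cor:deform} gives
\begin{equation}\label{eq:u}
Mu\ge\mu(A)\ge\frac12+\sqrt{\frac3{8k}}-\mu(\partial A)>\frac12+\sqrt{\frac3{8k}}-b.
\end{equation}
In each of three cases we deduce that $\mu(\partial A)\ge b$, which completes the proof.

\medskip\noindent\textbf{Case A: $a=1$ and $k\ge5$.} If $\theta=0$, then $\mu(\partial A)\ge\pi_1\theta'\ge\mu(A)$, contrary to Corollary~\ref{cor:ratio}. So layer $0$ lies in $\partial A$, and
\[
\mu(\partial A)\ge\pi_0+\pi_2(u-\theta')+\pi_3\theta'\ge\pi_0+\pi_3u.
\]
For $k=5,6,7$, inequality~\eqref{eq:u} gives $u\ge0.71$, $0.69$, $0.67$ respectively. Hence $\mu(\partial A)\ge0.293$, $0.297$, $0.299$, whereas $b\le0.292$, $0.295$, $0.294$.

For $k\ge8$ we have $b\le\beta\le\beta_7<0.274$, so $\mu(A)>0.363$. Moreover $\pi_0=(1-\frac3{2k})^{k-1}\ge e^{-3/2}>0.223$. The ratios $\pi_2/\pi_1=\frac{3(k-2)}{2(2k-3)}$ and $\pi_3/\pi_2=\frac{k-3}{2k-3}$ increase with $k$, so $\pi_3/M\ge45/286$. Thus $\mu(\partial A)>0.223+\frac{45}{286}\cdot0.363>0.28$.

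\medskip\noindent\textbf{Case B: $a\ge2$ and $k\ge9$.} The ratios
\[
P:=\frac{\pi_{a-1}}{\pi_a}=\frac{a(2a'+1)}{(2a+1)(a'+1)}\qquad\text{and}\qquad
Q:=\frac{\pi_{a+2}}{\pi_{a+1}}=\frac{(2a+1)(a'-1)}{(a+2)(2a'+1)}
\]
increase in both $a$ and $a'$. Evaluating them at $(a,a')=(2,6),(3,5),(4,4)$ shows that $P\ge3/5$ and $P+Q\ge6/5$. Since $\pi_a\ge\pi_{a+1}$, it follows that $B\ge\frac35M$. Now~\eqref{eq:tanner} gives $\mu(\partial A)\ge\frac35\mu(A)$, and~\eqref{eq:u} yields
\[
\mu(\partial A)\ge\frac38\Bigl(\frac12+\sqrt{\frac3{8k}}\Bigr)>\frac3{16}+\frac{0.229}{\sqrt k}>\beta.
\]
For the last step, $\beta<0.261$ when $k=9$, and $\beta<0.802/\sqrt k$ when $k\ge10$ by Fact~\ref{fact:bin}(i).

\medskip\noindent\textbf{Case C: the seven remaining pairs $(k,a)$.} In the following table, $b$ and $M$ are rounded up and the other values are rounded down. The number $u_0$ is the lower bound on $u$ given by~\eqref{eq:u}.
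\[
\begin{array}{c|c|cccc|c}
(k,a)&b&M&B&C&u_0&Bu_0+C(F(u_0)-u_0)\\\hline
(4,1)&0.2872&0.7032&0.2968&0.4921&0.73&0.307\\
(5,2)&0.2916&0.6250&0.3125&0.4375&0.77&0.298\\
(6,2)&0.2942&0.5908&0.3291&0.4325&0.77&0.302\\
(7,2)&0.2938&0.5689&0.3361&0.4276&0.76&0.298\\
(7,3)&0.2938&0.5469&0.3281&0.4062&0.80&0.297\\
(8,2)&0.2735&0.5537&0.3394&0.4234&0.80&0.303\\
(8,3)&0.2735&0.5217&0.3328&0.3999&0.84&0.304
\end{array}
\]
The right-hand side of~\eqref{eq:tanner} is concave in $u$. It exceeds $b$ at $u=u_0$ and at $u=1$, where it equals $B$. So it exceeds $b$ on all of $[u_0,1]$.\qed

\section{Building the cycle: proof of Lemma~\ref{lem:embed}}\label{sec:embed}

We follow the blow-up cover method of Lang and Sanhueza-Matamala~\cite{LS24}, keeping track of colours. From their work we need only the following statement about very dense hypergraphs. A \emph{transversal} of a list of disjoint sets consists of one vertex from each set.

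\begin{thm}[Lang and Sanhueza-Matamala {\cite[Theorems~1.1 and~2.9]{LS24}}]\label{thm:LS}
Let $t\ge3$ and $m\ge1$ be fixed, let $n$ be large, and let $n_1,\dots,n_N\in[m]$ have sum $n$. If $\mathcal T$ is an $n$-vertex $t$-graph with $\delta_1(\mathcal T)\ge(1-\frac1{4t})\binom{n-1}{t-1}$, then $V(\mathcal T)$ has a partition into clusters of sizes $n_1,\dots,n_N$ such that every transversal of $t$ cyclically consecutive clusters is an edge.
\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Choose integers with $1/n\ll1/m\ll1/M\ll1/q\ll\delta,1/C$ and $1/C\ll1/t$. Apply Theorem~\ref{thm:LS} with clusters of size $m$ or $m+1$ and with $N$ divisible by $t$. Group the clusters into \emph{blocks} of $t$ consecutive clusters.

Call a list of disjoint vertex sets \emph{homogeneous} if all its transversals induce the same labelled coloured $k$-graph in $H$, its \emph{pattern}. By repeated use of the pigeonhole principle, sufficiently big sets have homogeneous subsets of any prescribed size.

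From each block, greedily remove \emph{cells}: homogeneous lists of $t$ parts of size $q$, one from each cluster. We can continue until at most $M$ vertices remain in each cluster. A block then has at most $tM$ leftover vertices and at least $(m-M)/q\ge tM$ cells. Assign its leftover vertices to distinct cells of the block. List all cells cyclically, block by block, and let $T_1,\dots,T_L$ be transversals of them. We first join consecutive cells, and then cover each cell.

\medskip\noindent\textbf{Joining consecutive cells.} Let $Q,Q'$ be consecutive cells with patterns $R,R'$, and let $v$ be the leftover vertex assigned to $Q$, if there is one. In each of the $2t$ parts choose $C$ vertices not yet used, so that these sets, together with $\{v\}$, are homogeneous. We construct a tight walk in their pattern.

Replace the parts of $Q$ by those of $Q'$ one at a time, in order. Each intermediate list lies in $t$ consecutive clusters, so we obtain $\eta$-dense patterns $R=R_0,R_1,\dots,R_t=R'$. Applying Lemma~\ref{lem:dominant}(v) to the $t-1$ common vertices shows that $K(R_{j-1})$ and $K(R_j)$ share an edge. By Lemma~\ref{lem:dominant}(iii), there is thus a tight walk from any ordered edge of $K(R)$ to an ordered edge of $K(R')$.

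If $v$ exists, let $y\in V(R)$ correspond to its cluster. Replacing $y$ by $v$ gives another $\eta$-dense pattern $R^*$. Identify $v$ with $y$, and apply Lemma~\ref{lem:intersect} to the links in $K(R)$ and $K(R^*)$ of a $d$-tuple starting with $y$. We obtain a $(k-1)$-tuple $x$ such that $(y,x)$ is an ordered edge of $K(R)$ and $(v,x)$ is an ordered edge of $R^*$. In this case we begin the walk with $(y,x,v,x,y,x)$.

The length of the walk can be bounded in terms of $t$, so we may assume that it has at most $C$ terms. Replacing its terms by distinct vertices from the chosen sets gives a tight path in $H$, which we call a \emph{connector}.

\medskip\noindent\textbf{Covering a cell.} Fix a colour $i$ and a cell with pattern $R$, and put $K=K(R)$. The incoming connector ends with a copy of an ordered edge $f$ of $K$, and the outgoing connector starts with a copy of an ordered edge $f'$. Let $q_y$ count the vertices in part $y$ that are either unused or in one of these two copies. Then $q-2C\le q_y\le q$. Below, $O(1)$ denotes a quantity bounded in terms of $t$ and $C$.

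By Lemma~\ref{lem:dominant}(iv) and convexity, $K$ has a perfect fractional matching $\omega$ with positive weights in which colour $i$ has share at least $\varphi_i(R)-\delta/2$. There are finitely many patterns, so $\omega$ may be fixed before $q$ is chosen. By Lemma~\ref{lem:dominant}(iii), there is a tight walk $W$ in $K$ from $f$ to $f'$ that contains an ordering of every edge of $K$, in disjoint positions, and whose number of terms is $O(1)$ and congruent to $\sum_yq_y$ modulo $k$.

Let $\mathbf z$ count the visits of $W$ to each vertex, and let $\mathbf 1_e$ be the indicator vector of an edge $e$. The integer vector
\[
(q_y)_y-\mathbf z-\sum_{e\in K}\lfloor q\omega(e)\rfloor\mathbf 1_e
\]
has entries $O(1)$ and sum divisible by $k$. By Lemma~\ref{lem:dominant}(ii), each $\e_y-\e_{y'}$ is a difference of two vectors $\mathbf 1_e$. So the displayed vector is an integer combination of the $\mathbf 1_e$ with coefficients $O(1)$. Consequently
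\[
(q_y)_y=\mathbf z+\sum_{e\in K}n_e\mathbf 1_e\qquad\text{for integers }n_e=q\omega(e)+O(1)\ge0.
\]
For each $e$, insert $n_e$ further copies of its ordering immediately after its chosen occurrence in $W$. The result is a tight walk from $f$ to $f'$ that visits each $y$ exactly $q_y$ times. By homogeneity it yields a tight path that joins the two connectors and covers the rest of the cell. Each inserted copy of $e$ contributes $k$ edges of colour $c(e)$, so this path has at least $(\varphi_i(R)-\delta/2)qt-O(1)$ edges of colour $i$.

These paths and the connectors form a tight Hamilton cycle. As $n\le L(qt+1)$ and $q$ is large, it has the required number of edges of colour $i$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:plain}}\label{sec:main}

Put $\eta:=\alpha/2$, and choose
\[
1/n\ll\delta\ll1/t\ll\rho\ll\gamma\ll\alpha.
\]
Fix a vertex $v$, and choose $v_2,\dots,v_t\in V(H)$ independently and uniformly at random. Let $R^-:=H[\{v_2,\dots,v_t\}]$ and $R:=H[\{v,v_2,\dots,v_t\}]$. The $t$ vertices are distinct with probability $1-o(1)$ as $n\to\infty$. Condition on the distinct vertices in any $d$ positions. The measure of their link in the sample has mean at least $1-b+\alpha-O(1/t)$, and changing one other vertex changes it by $O(1/t)$. McDiarmid's inequality and a union bound show that $R$ and $R^-$ are both $\eta$-dense with probability at least $1-t^{-2}$.

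For Theorem~\ref{thm:plain}, take $r=1$ and apply Lemma~\ref{lem:embed} to the $t$-graph of all $t$-sets that induce an $\eta$-dense $k$-graph.

For Theorem~\ref{thm:main}, let $r\ge2$. For a colour $i$, let $\mathcal T_i$ consist of the $t$-sets $T$ such that $H[T]$ is $\eta$-dense and either is not rigid or has $\varphi_i(H[T])\ge1/r+\gamma$. We claim that some $\mathcal T_i$ satisfies the degree condition of Lemma~\ref{lem:embed}. Note that the distribution of $R^-$ does not depend on $v$.

Suppose first that the probability that $R^-$ is $\eta$-dense and rigid, with $t-1$ vertices, is less than $t^{-2}$. When $R$ and $R^-$ are both $\eta$-dense, rigidity of $R$ implies rigidity of $R^-$ by Lemma~\ref{lem:dominant}(v). So, for every $v$ and $i$, we have $V(R)\in\mathcal T_i$ with probability at least $1-3t^{-2}$.

Otherwise, by Lemma~\ref{lem:key}, there are a colour $i$ and a set $\mathcal A$ of $(t-1)$-tuples of distinct vertices, of probability at least $t^{-2}/r$, each inducing a rigid $\eta$-dense $k$-graph with $\varphi_i\ge1/r+2\gamma$. Apply McDiarmid's inequality to the Hamming distance from $\mathcal A$. With probability at least $1-t^{-2}$, the tuple $(v_2,\dots,v_t)$ differs in at most $\rho t$ entries from a member of $\mathcal A$. Let $R'$ be the $k$-graph induced by that member, and let $Y:=V(R)\cap V(R')$.

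Suppose that $R$ is $\eta$-dense and rigid. By Lemma~\ref{lem:dominant}(v), the potentials of $R$ and $R'$ both restrict to potentials of $H[Y]$. By Fact~\ref{fact:rigid} they agree on $Y$, and each of their coordinates varies by at most $1$. Hence
\[
|\varphi_i(R)-\varphi_i(R')|\le2k(\rho+1/t)\le\gamma.
\]
So again, for every $v$, we have $V(R)\in\mathcal T_i$ with probability at least $1-3t^{-2}$. This proves the claim.

Apply Lemma~\ref{lem:embed} to this $\mathcal T_i$ to obtain $T_1,\dots,T_L$. For each colour $h$, let $\Phi_h$ be the average of $\varphi_h(H[T_j])$ over $j$. If fewer than $\gamma L/2$ of the $H[T_j]$ are non-rigid, then
\[
\Phi_i\ge(1-\gamma/2)(1/r+\gamma)\ge1/r+\gamma/2.
\]
Suppose instead that at least $\gamma L/2$ are non-rigid. There are finitely many coloured $k$-graphs on $t$ vertices, so by Fact~\ref{fact:rigid} there is $\zeta=\zeta(k,r,t)>0$ such that $\sum_h\varphi_h\ge1+\zeta$ for each non-rigid one. The rigid ones have $\sum_h\varphi_h=1$. Hence some colour $h$ has $\Phi_h\ge1/r+\zeta\gamma/(2r)$.

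In both cases some $\Phi_h$ is at least $1/r+2\delta$, and Lemma~\ref{lem:embed} gives a tight Hamilton cycle with at least $(1/r+\delta)n$ edges of colour $h$.\qed

\section{Concluding remarks}\label{sec:concl}

Comparing $\kappa_{k,r}$ with $\beta_{k-1}$ shows that colour bias rarely costs anything in the degree condition. For $k\ge3$, the thresholds in Theorems~\ref{thm:main} and~\ref{thm:plain} differ exactly when $d=1$ and either $k=3$ or
\[
(k,r)\in\{(4,2),(4,3),(4,4),(5,2),(6,2)\}.
\]

Our results are asymptotic, and we have not determined the exact degree conditions for large $n$. Our argument also gives a very small value of $\delta$. For $d=k-1$ and two colours, Sun~\cite{Sun} obtained a bias that is linear in $\alpha$. It would be interesting to know whether $\delta$ can be taken linear in $\alpha$ throughout the range of Theorem~\ref{thm:main}.

\end{document}
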